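# The Calderón problem on an arbitrary boundary patch for Hölder conductivities of exponent greater than one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a scalar conductivity of class $C^{0,\alpha}$, $\alpha>1/2$, on a Lipschitz domain in $\mathbb R^n$, $n\ge2$, is determined by voltage and current measurements on any nonempty open subset of the boundary. The proof carries the convexification method of Caro and Rogers over to the operator $\Delta_x-\Delta_y$ acting on pairs of points.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. For a positive conductivity $\gamma$ and $f,g\in H^{1/2}(\partial\Omega)$ supported in $\Gamma$, put
$$\Lambda_\gamma^\Gamma(f,g)=\int_\Omega\gamma\nabla u_f\cdot\nabla u_g,$$
where $\operatorname{div}(\gamma\nabla u_f)=0$ and $u_f|_{\partial\Omega}=f$. The *local data problem* asks whether $\Lambda^\Gamma_\gamma$ determines $\gamma$.

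**Theorem 1.** *Let $n\ge2$ and $1/2<\alpha\le1$. If $\gamma_1,\gamma_2\in C^{0,\alpha}(\overline\Omega)$ are positive and $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$, then $\gamma_1=\gamma_2$.*

### Previous results

*Partial data.* For $n\ge3$, Kenig, Sjöstrand and Uhlmann [10] and Isakov [9] proved uniqueness under geometric conditions on the measurement sets. Under such conditions, Krupchyk and Uhlmann [11] treated conductivities with about $3/2$ derivatives.

For arbitrary $\Gamma$, Imanuvilov, Uhlmann and Yamamoto [8] treated sufficiently smooth conductivities in the plane. In dimensions $n\ge3$, a recent preprint of OpenAI [14] proves uniqueness for smooth metrics, and hence for $C^\infty$ scalar conductivities. Its method is applied to Schrödinger potentials in [4].

*Full data.* For $n\ge3$, the theorem of Sylvester and Uhlmann [16] was extended to $C^1$ conductivities by Haberman and Tataru [6], and to Lipschitz conductivities by Caro and Rogers [2]. Bounded $W^{1,n}$ conductivities were treated by Haberman [5] for $n=3,4$, and by Chen, Jiang, Liu and Tao [3] in higher dimensions.

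On the Hölder scale, the best result I know is due to M. Liu [13]. It requires $n=3$ and $\alpha>(37-2\sqrt{134})/17\approx0.8146$. For bounded measurable conductivities, uniqueness holds in the plane [1], while the preprint [15] gives a counterexample in dimension three.

### What is new

For arbitrary $\Gamma$ and $n\ge3$, Theorem 1 lowers the regularity from $C^\infty$ to $C^{0,\alpha}$, $\alpha>1/2$. In particular, it settles the local data problem for Lipschitz conductivities.

It is also new for full data. It lowers Liu's exponent to $1/2$ when $n=3$, and to my knowledge no exponent below one was known for $n\ge4$. Nothing is claimed for $\alpha\le1/2$.

### Method and credit

Caro and Rogers convexify a Carleman weight to create a positive commutator. They then move the estimate to a lower level of regularity, where the gain absorbs the rough coefficient. We follow the same two steps for $\Delta_x-\Delta_y$. Our convexified weight is a function of the distance $d(x,y)$ in a negatively curved conformal metric (Section 5). We lower the regularity by averaging over simultaneous translations of $x$ and $y$ (Section 6).

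We apply the estimate to a mixed Green kernel. The scheme of attaching an exterior cap, continuing this kernel, and taking its flux on shrinking spheres appears in [14]. The mollification of the coefficient in Lemma 2 is the device used in [13] for unique continuation. Lemma 3 imitates the cutoff proof of Hartogs' theorem. The use of negative curvature is in the spirit of the Mukhometov–Pestov identities.

No theorem from the cited preprints is used. We use only classical elliptic estimates, Hörmander's Carleman estimate, and basic facts about Jacobi fields.

All functions are real. Decreasing $\alpha$, we write
$$\alpha=\tfrac12+4\varepsilon,\qquad 0<\varepsilon\le\tfrac1{10},\qquad \eta=\varepsilon/100 .$$
We denote by $m_\kappa$ a standard radial mollifier supported in the ball of radius $1/\kappa$.

## 2. An extension lemma

Call a smooth function $\varphi$ a *weight* on a closed ball $\overline B$ if $\nabla\varphi\neq0$ there and $\nabla^2\varphi$ has positive trace on every 2-plane containing $\nabla\varphi$. This condition is unchanged if it is computed in a conformal metric. For a weight, Hörmander's estimate [7, §8.3] states that
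$$\tau^{3/2}\|e^{\tau\varphi}u\|_2+\tau^{1/2}\|e^{\tau\varphi}\nabla u\|_2\le C\|e^{\tau\varphi}\Delta u\|_2$$
for large $\tau$ and smooth $u$ supported in a slightly larger ball.

**Lemma 2.** *Let $\varphi$ be a weight on $\overline B$, and let $\gamma\in C^{0,\alpha}$ be positive. Suppose that $u\in H^1$ is supported in $\overline B$ and $\operatorname{div}(\gamma\nabla u)=\operatorname{div}A+f$. Then, for large $\tau$ and with norms over a slightly larger ball,*
$$\tau\|e^{\tau\varphi}u\|_2+\|e^{\tau\varphi}\nabla u\|_2\lesssim\tau^{1/2}\|e^{\tau\varphi}A\|_2+\tau^{-1/2}\|e^{\tau\varphi}f\|_2 .$$

*Proof.* First let $\gamma=1$. Hörmander's estimate gives the required bound for $m_\tau*u$. Also $u-m_\tau*u=E_\tau*\Delta u$, where $|\widehat E_\tau(\xi)|\lesssim(\tau+|\xi|)^{-2}$. By the mean value property, $E_\tau$ is supported in the ball of radius $1/\tau$. Hence
$$\tau\|u-m_\tau*u\|_2+\|\nabla(u-m_\tau*u)\|_2\lesssim\|A\|_2+\tau^{-1}\|f\|_2 .$$
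This persists with the factor $e^{\tau\varphi}$, as one sees by splitting $A$ and $f$ over cubes of side $1/\tau$.

In general, divide the equation by $m_\tau*\gamma$. This gives $\Delta u=\operatorname{div}A_1+f_1$ with
$$|A_1|\lesssim|A|+\tau^{-\alpha}|\nabla u|,\qquad |f_1|\lesssim|f|+\tau|A|+\tau^{1-\alpha}|\nabla u| .$$
The gradient terms enter the estimate with the factor $\tau^{1/2-\alpha}$ and are absorbed. ∎

By the usual cutoff argument, Lemma 2 gives *unique continuation* in every dimension: a solution on a connected open set that vanishes on a nonempty open subset is zero.

Put $P=\operatorname{div}_x\gamma_2(x)\nabla_x$ and $Q=\operatorname{div}_y\gamma_1(y)\nabla_y$. A *bisolution* is a function $K(x,y)\in H^1_{\rm loc}$ with $PK=QK=0$. It solves the conductivity equation in $\mathbb R^{2n}$ with coefficient $\gamma_2(x)\gamma_1(y)$. It is therefore of class $C^{1,\alpha}$ and has the unique continuation property. Difference quotients in one variable and Caccioppoli's inequality in the other show that $\nabla_x\nabla_yK\in L^2_{\rm loc}$.

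**Lemma 3.** *Let $\varphi_i$ be a weight on $\overline B_i$, and put $\Phi=\varphi_1(x)+\varphi_2(y)$. Let $\Sigma\subset\overline B_1\times\overline B_2$ be compact, with $\Phi<0$ on $\Sigma\cap\partial(B_1\times B_2)$. Let $K$ be a bisolution on $(B_1\times B_2)\setminus\Sigma$, and let $c>\max(0,\max_\Sigma\Phi)$. Then some bisolution on $(B_1\times B_2)\cap\{\Phi>0\}$ equals $K$ where $\Phi>c$.*

*Proof.* By Lemma 2 and orthogonal projection, $P$ on $H^1_0(B_1)$ has a linear left inverse $R_\tau$. It is defined on the elements of $H^{-1}(\mathbb R^n)$ supported in $\overline B_1$, and
$$\|e^{\tau\varphi_1}R_\tau f\|_{H^1}\le C\tau^2\|e^{\tau\varphi_1}f\|_{H^{-1}} .$$
Let $R'_\tau$ be the corresponding left inverse of $Q$. These operators act on the Hilbert tensor products of the spaces involved, and operators in different variables commute.

Choose a closed neighbourhood $\Sigma'$ of $\Sigma$ on which $\Phi<c$, and such that $\Sigma'\cap\{\Phi\ge0\}$ is compact in $B_1\times B_2$. Let $\chi$ be smooth, zero near $\Sigma$, and one outside $\Sigma'$. Let $\chi'\in C_c^\infty(B_1\times B_2)$ be one near $\Sigma'\cap\{\Phi\ge0\}$. Set
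$$f=\chi'P(\chi K)\in H^{-1}\otimes H^1,\qquad g=\chi'Q(\chi K)\in H^1\otimes H^{-1},\qquad e=Qf-Pg .$$
Then $e\in H^{-1}\otimes H^{-1}$ has compact support in $\{\Phi<0\}$, and
$$R_\tau f-R'_{\tau'}g=R_\tau R'_{\tau'}e,\qquad QR_\tau f=g+R_\tau e,\qquad PR'_\tau g=f-R'_\tau e .$$
For $|\tau-\tau'|\le1$, each term containing $e$ is exponentially small on compact subsets of $\{\Phi>0\}$.

It follows that, along integers $\tau\to\infty$, both $R_\tau f$ and $R'_\tau g$ converge in $H^1_{\rm loc}(\{\Phi>0\})$ to the same function $v$. On that set $Pv=P(\chi K)$ and $Qv=Q(\chi K)$. Since $\|e^{\tau\Phi}R_\tau f\|_2\lesssim e^{c\tau}$, we have $v=0$ where $\Phi>c$. The required bisolution is $\chi K-v$. ∎

## 3. Reduction to a local statement

Let $p$ be a unit vector, and put
$$D=\overline B(p/2,1/2),\qquad V=B(p,1/4),\qquad t(x)=1-|x|^2 .$$
Note that $t(x)\ge|x-p|^2$ on $D$.

**Proposition 4.** *Let $\gamma_1,\gamma_2\in C^{0,\alpha}(\overline V)$ be positive and equal on $V\setminus D$. Let $K$ be a bisolution on*
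$$\{(x,y)\in V\times V:x\ne y\}\setminus(D\times D).$$
*Suppose that on $(V\setminus D)^2$ we have $-QK(x,\cdot)=\delta_x$ and, locally uniformly, $|K|\lesssim|x-y|^{7/4-n}$. Then $\gamma_1=\gamma_2$ near $p$.*

*Proof that Proposition 4 implies Theorem 1.* We first show that $\gamma_1=\gamma_2$ on $\Gamma$. Fix $x_0\in\Gamma$. Take $\gamma_1$-solutions $u_k$ of energy one whose traces $f_k$ are supported in $\Gamma\cap B(x_0,1/k)$. They are bounded in $H^1$, and every weak limit is a solution with zero trace. Thus $u_k\to0$ in $L^2$. By Caccioppoli's inequality, their energy concentrates at $x_0$. Dirichlet's principle gives
$$1=\Lambda^\Gamma_{\gamma_2}(f_k,f_k)\le\int_\Omega\gamma_2|\nabla u_k|^2\longrightarrow\gamma_2(x_0)/\gamma_1(x_0).$$
The reverse inequality follows by symmetry.

In a Lipschitz chart, push the boundary outward over a small disc compactly contained in $\Gamma$. This gives a domain $\Omega'\supset\Omega$ with a connected cap $E=\Omega'\setminus\overline\Omega$. Extend both conductivities to $E$ by making them constant on the vertical lines of the chart. The extensions are $C^{0,\alpha}$ and agree on $E$.

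Let $G_i$ be the Dirichlet Green function of $-\operatorname{div}\gamma_i\nabla$ on $\Omega'$. It is symmetric and is $O(|x-y|^{2-n})$, with a logarithm when $n=2$ [12].

Let $u\in H^1_0(\Omega')$ solve the first equation with a source in $C_c^\infty(E)$. Replace $u$ inside $\Omega$ by the $\gamma_2$-solution with the same trace. All functions in $H^1_0(\Omega')$ have traces on $\partial\Omega$ supported in $\Gamma$. The hypothesis therefore shows that the new function solves the second equation with the same source. Hence $G_1=G_2$ on $E\times E$.

Let $U$ be the component containing $E$ of the interior of $\{\gamma_1=\gamma_2\}$. Unique continuation in each variable gives $G_1=G_2$ on $U\times U$. Consequently
$$K(x,y)=\begin{cases}G_1(x,y),&x\in U,\\ G_2(x,y),&y\in U\end{cases}$$
is a well-defined bisolution off the diagonal.

Suppose $U\ne\Omega'$. Then some point $p\in\Omega'\cap\partial U$ lies on the boundary of arbitrarily small balls contained in $U$. Map one such ball to the interior of $D$ by a similarity, and invert in $\partial D$. A conformal change of variables preserves the class of scalar conductivity equations: it multiplies both transported conductivities by the same smooth positive factor.

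We are now in the setting of Proposition 4. So $\gamma_1=\gamma_2$ near $p$, which contradicts $p\in\partial U$. ∎

The rest of the paper proves Proposition 4.

## 4. Continuation up to the diagonal

### Convexified metrics

For $0<t_0<1$, $\lambda_0\ge1$ and real $N\ge1$, put
$$s_N(u)=\frac{\log(1+e^{Nu})}{N},\qquad \lambda_N(x)=\lambda_0\,e^{|x|^2}\Big(\tfrac12s_N(t(x)-t_0)\Big)^{-1/\eta}.$$
The function $s_N$ is increasing and log-concave in $u$, decreasing in $N$, and at least $\max(u,0)$. Moreover $|s_N^{(k)}|\le C_ks_N^{1-k}$ for $k\ge1$; by scaling, it suffices to check this for $N=1$. We obtain the following properties.

* $\lambda_N\ge\lambda_0$, and $\lambda_N$ increases with $N$.
* On $\{t\ge2t_0\}$, $\lambda_N$ is bounded independently of $N$.
* $N^{-1}\log\lambda_N\to\eta^{-1}(t_0-t)_+$ locally uniformly.
* With constants independent of $N$ and $\lambda_0$,
$$\nabla^2\log\lambda_N\ge2I\ \text{ on }\mathbb R^n,\qquad |\nabla^k\log\lambda_N|\le C_k\lambda_N^{k\eta}\ \text{ for }|x|\le2,\ k\ge1. \tag{1}$$

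Write $H=\log\lambda_N$. On the plane spanned by Euclidean orthonormal vectors $e_1,e_2$, the metric $\tilde g=\lambda_N^2dx^2$ has curvature
$$\lambda_N^{-2}\Big(\sum_{i=1}^2\big[(\partial_{e_i}H)^2-\nabla^2H(e_i,e_i)\big]-|\nabla H|^2\Big)\le-4\lambda_N^{-2}.$$
The metric is complete, so its distance $d_N$ is smooth off the diagonal. The second variation formula gives, in the product metric,
$$\tilde\nabla^2d_N\big((\xi_1,\xi_2),(\xi_1,\xi_2)\big)\ge\int_0^{d_N}\big(|J'|^2+4\lambda_N^{-2}|J|^2\big). \tag{2}$$
Here $J$ is the Jacobi field along the geodesic from $x$ to $y$ whose end values are the normal components $\xi_1^\perp$ and $\xi_2^\perp$.

### The continuation

Put $V_1=B(p,1/6)$ and $D_1=D\cap\overline B(p,1/8)$.

**Proposition 5.** *For some $\delta>0$, there is a bisolution on*
$$\{(x,y)\in V_1\times V_1:x\ne y,\ t(x)<\delta/2\}$$
*that equals $K$ when $x\notin D$.*

*Proof. Step 1: continuation near $y=p$.* Let $S$ be the set of $x\in V\setminus\{p\}$ such that some bisolution near $(x,p)$ equals $K$ for $y\notin D$. This set is open and contains $V\setminus D$. By unique continuation in $y$, the local extensions fit together over any compact subset of $S$, for $y$ in a common ball about $p$.

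We claim that $S=V\setminus\{p\}$. Otherwise some closed ball $\overline B(q,\rho)\subset V\setminus\{p\}$ meets the complement of $S$ in exactly one point $x_0$, on its boundary. Take a small ball $B_1$ about $x_0$ and put
$$\varphi=e^{-\beta|x-q|^2}-e^{-\beta\rho'^2}.$$
For large $\beta$ this is a weight on $\overline B_1$. For $\rho'$ slightly larger than $\rho$, we have $\varphi(x_0)>0$, and $\{\varphi\ge0\}\cap\partial B_1$ has an open neighbourhood $S'\Subset S$.

For a small ball $B_2$ about $p$, the function $K$ is thus defined on $B_1\times B_2$ outside
$$\Sigma=(\overline B_1\setminus S')\times(\overline B_2\cap D).$$
Since $t\ge|y-p|^2$ on $D$, Lemma 3 applies to $\Phi=\theta\varphi(x)-t(y)$ for small $\theta>0$, with $c=O(\theta)$. It gives a bisolution on $\{\Phi>0\}$, a set containing $(x_0,p)$.

For $x$ near $x_0$, this bisolution equals $K$ on a nonempty open part of the connected set $\{y\in B_2:t(y)<0\}$, and hence on all of that set. By unique continuation again, it equals $K$ for all $y\notin D$ near $p$. So $x_0\in S$, which proves the claim.

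Apply the claim to the shell $1/8\le|x-p|\le1/6$, and then exchange $x$ and $y$. For small $\delta$, we obtain an extension of $K$ to
$$\mathcal O=\{(x,y)\in V_1\times V_1:x\ne y,\ \min(t(x),t(y))<\delta\}\setminus(D_1\times D_1).$$

*Step 2: shrinking tubes.* Take $t_0=\delta/2$ and $\lambda_0=1$. Fix $\rho$ larger than the $d_1$-diameter of $V_1$, and larger than the $d_N$-diameter of $\{t\ge\delta\}$ for every $N$. Put
$$\mathcal O_N=\mathcal O\cup\{(x,y)\in V_1\times V_1:d_N(x,y)>\rho\}.$$
These sets increase with $N$. Also $\mathcal O_1=\mathcal O$ and $\mathcal O_N\setminus\mathcal O\subset D_1\times D_1$.

Since $d_N$ has no local maximum, every component of $\mathcal O_N$ meets $\mathcal O$. So extensions to $\mathcal O_N$ are unique. As $\mathcal O_N=\bigcup_{N'<N}\mathcal O_{N'}$ for $N>1$, the set of $N$ for which an extension exists is closed. We show that it is open.

Suppose $K$ extends to $\mathcal O_N$. Let $X_0=(x_0,y_0)\in D_1\times D_1$ satisfy $d_N(X_0)=\rho$. By (2), the Hessian of $d_N$ at $X_0$ is at least $3c_0(|\xi_1^\perp|^2+|\xi_2^\perp|^2)$ for some $c_0>0$.

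Choose $\varphi_1,\varphi_2$ vanishing at $x_0,y_0$, with gradients equal to the partial gradients of $d_N$ there. Give them the $\tilde g$-Hessians
$$2c_0|\xi^\perp|^2-c_0|\xi^\parallel|^2$$
at these points. They are weights on small balls, and near $X_0$
$$\varphi_1(x)+\varphi_2(y)\le d_N-\rho-c_1|(x,y)-X_0|^2$$
for some $c_1>0$.

Apply Lemma 3 with $\Sigma=\{d_N\le\rho\}$ and $\Phi=\varphi_1+\varphi_2+\theta$, where $\theta>0$ is small. Choose a neighbourhood of $X_0$ in $\{\Phi>0\}$ on which $\{d_N>\rho\}$ is connected. Take $c>\theta$ so close to $\theta$ that this neighbourhood meets $\{\Phi>c\}$. We obtain a bisolution near $X_0$ that equals $K$ on $\{d_N>\rho\}$.

It also equals $K$ on $\mathcal O$ near $X_0$. Indeed, in a small product neighbourhood $\omega_1\times\omega_2$, the set $\mathcal O$ is the union of $(\omega_1\setminus D_1)\times\omega_2$ and $\omega_1\times(\omega_2\setminus D_1)$. Since $D_1$ is a convex body, we can arrange that each of these sets is either empty, or connected with $X_0$ in its closure. In the latter case it meets $\{d_N>\rho\}$, because both partial gradients of $d_N$ are nonzero.

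Cover the compact set of such points $X_0$ by finitely many balls centred on it, with the local extensions defined on the tripled balls. If two of the balls meet, the smaller lies in the triple of the larger and meets $\mathcal O_N$. So the extensions agree. Their domains, together with $\mathcal O_N$, contain $\mathcal O_{N'}$ for some $N'>N$.

Thus $K$ extends to every $\mathcal O_N$. Finally, $d_N(x,y)\to\infty$ whenever $t(x)<\delta/2$ and $y\neq x$. ∎

We keep the name $K$ for this extension. So far we know nothing about its growth at the diagonal.

## 5. A convexified Carleman estimate

### Notation

From now on $t_0=\delta/10$. Choose $\sigma>0$ with
$$(n-\varepsilon)(t_0+\sigma)<n(t_0-\sigma). \tag{3}$$
Let $V_0$ be an open neighbourhood of $D_0=D\cap\{t\le3t_0\}$ with compact closure in $V_1\cap\{-\sigma<t<\delta/2\}$. Write
$$X=(x,y),\quad r=|x-y|,\quad \lambda=\lambda_N(x),\quad d=d_N(x,y),\quad \ell=\lambda^{-4\eta},$$
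$$\nabla_\pm=\nabla_x\pm\nabla_y,\qquad \Box=\Delta_x-\Delta_y=\nabla_+\cdot\nabla_- .$$
We work in the region
$$\mathcal R=\{x\in V_0,\ 0<r<10\ell\}.$$
The parameter $\lambda_0$ will be large. **Constants implicit in $\lesssim$ are independent of $N$ and $\lambda_0$.**

Rescale about a point of $\mathcal R$ by the factor $r$. By (1), the normalized metric is Euclidean up to $O(\lambda^\eta r)$ in every $C^k$ norm. Smooth dependence of geodesics on the metric shows that parallel transport $\Pi$ from $x$ to $y$ is $I+O(\lambda^\eta r)$. It also gives, for $i=1,2$,
$$d=\lambda r\,(1+O(\lambda^\eta r)),\qquad |\nabla^i\log d|\lesssim r^{-i},\qquad |\nabla^{i-1}\nabla_+\log d|\lesssim\lambda^\eta r^{1-i}. \tag{4}$$

Along the unit speed geodesic $c$ from $x$ to $y$, the Jacobi equation gives
$$\tilde\Delta_yd=\frac{n-1}d-\int_0^d\frac{s^2}{d^2}\operatorname{Ric}(\dot c,\dot c)\,ds+O\big(d^3\sup|\mathrm{Rm}|^2\big).$$
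The same formula holds for $\tilde\Delta_xd$ with $(d-s)^2$ in place of $s^2$. The constant part of the Ricci term cancels in the difference. By (1), $|\mathrm{Rm}|\lesssim\lambda^{2\eta-2}$ and $|\tilde\nabla\mathrm{Rm}|\lesssim\lambda^{3\eta-3}$. Using also the sign of the curvature, we obtain on $\mathcal R$
$$\frac{n-1}d\le\tilde\Delta_xd,\ \tilde\Delta_yd\le\frac{n-\frac12}{d},\qquad |\tilde\Delta_xd-\tilde\Delta_yd|\lesssim\lambda^{-2-\eta}d. \tag{5}$$

### The weight

Fix a small $r_0>0$ and let
$$M(\rho)=1+\sup\{|K(x,y)|:x\in\overline V_0,\ \rho\le r\le r_0\}.$$
Put $a=n-1+\varepsilon$. Choose a smooth nonincreasing function $j:(0,\infty)\to[a,\infty)$, equal to $a$ on $[1/2,\infty)$, such that
$$|\rho\partial_\rho\log j|\le\tfrac12j^\eta,\qquad |(\rho\partial_\rho)^2\log j|\lesssim j^{2\eta},\qquad \rho^{-1}\lesssim j^\eta. \tag{6}$$
Such a function can grow as fast as we like as $\rho\to0$. Indeed, as a function of $\log(1/\rho)$, the positive function $j^{-\eta}$ need only have small slope, bounded second derivative, and sufficiently rapid decay.

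Define $\Theta$ by $\rho\Theta'=j\Theta$, with $\Theta=\rho^a$ for $\rho\ge1/2$. We take $j$ so large that $\Theta(\rho)M(\rho^2)^4\to0$ as $\rho\to0$. By (6), $\Theta^{1/2}(j/\rho)^k$ is bounded near zero for every $k$. Therefore
$$\Theta(\rho)\,(j/\rho)^kM(\rho^2)^2\to0\quad\text{as }\rho\to0,\ \text{ for every }k. \tag{7}$$

On $\mathcal R$ we write $j=j(d)$ and $\mu=j/r$. The quantity $\mu$ is the local frequency of the weight. For $0\le b\le1$, put
$$\Theta_b(d)=\Theta(d)(1+d)^b,\qquad \|f\|_b^2=\int_{\mathcal R}\Theta_b(d)\,|f|^2\,dx\,dy.$$
Finally, let
$$\mathcal Lw=|\Box w|+\lambda^\eta r\,(|\Delta_xw|+|\Delta_yw|).$$

**Proposition 6.** *If $\lambda_0$ is large, $0\le b\le1$ and $w\in C_c^\infty(\mathcal R)$, then*
$$\|\mu w\|_b+\|\lambda^{-\eta}r^{-1}\nabla_+w\|_b\lesssim\|j^{-1/2}\mathcal Lw\|_b .$$

*Proof.* Put $u=(\lambda_N(x)\lambda_N(y))^{1-n/2}w$. Until the last step, all derivatives, norms and volumes refer to $\tilde g$.

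*The positive commutator.* For a function $f$, write $\hat\nabla f=(\nabla_xf,-\nabla_yf)$. Put
$$Z=\hat\nabla d,\qquad W=\Theta_b/d,\qquad q=|\nabla_xu|^2-|\nabla_yu|^2.$$
Since $Zd=0$, the divergence of $W(Zu)\hat\nabla u-\frac12WqZ$ equals
$$W(Zu)\,\tilde\Box u+W'(Zu)^2+W\,\nabla^2d(\hat\nabla u,\hat\nabla u)-\tfrac12Wq\,\tilde\Box d,$$
where $\tilde\Box=\tilde\Delta_x-\tilde\Delta_y$. Its integral is zero.

Let $h=\Pi\nabla_xu+\nabla_yu$. Then $|Zu|=|h^\parallel|$. Also $W'\ge(j-1)\Theta_b/d^2$, and $j-1\gtrsim j$ because $a>1$.

For a field $J$ along the geodesic, we have
$$|J(d)-\Pi J(0)|^2\le d\int|J'|^2,\qquad |J(0)|^2+|J(d)|^2\lesssim\frac1d\int|J|^2+d\int|J'|^2.$$
Since $d\le\lambda$, inequality (2) gives
$$W\,\nabla^2d(\hat\nabla u,\hat\nabla u)\gtrsim\Theta_b\big(d^{-2}|h^\perp|^2+\lambda^{-2}|\nabla^\perp u|^2\big).$$
Here $\nabla^\perp u$ consists of the normal components of both partial gradients. By (5) and Cauchy–Schwarz,
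$$\int\Theta_b\big(d^{-2}|h|^2+\lambda^{-2}|\nabla^\perp u|^2\big)\lesssim\int\Theta_b\big(j^{-1}|\tilde\Box u|^2+\lambda^{-2-\eta}|\nabla u|^2\big). \tag{8}$$

*Radial derivatives.* Fix $x$ and work in the variable $y$. Put $u_d=\langle\nabla u,\nabla d\rangle$ and $\omega(d)=\int_0^d\Theta_b$. Since $j$ is nonincreasing, $\omega\le d\,\Theta_b/(j+1)$.

Integrate the divergence of $\omega u_d\nabla u-\frac12\omega|\nabla u|^2\nabla d$, and drop the nonnegative Hessian term. This gives
$$\int(\Theta_b-\omega\tilde\Delta_y d)\,u_d^2\le\int(\Theta_b+\omega\tilde\Delta_y d)\,|\nabla_y^\perp u|^2+2\int\omega|u_d||\tilde\Delta_yu| .$$
By (5) and $j+1\ge n$, we have $0\le\omega\tilde\Delta_yd\le(1-\frac1{2n})\Theta_b$.

Next, (5) and (6) give
$$\operatorname{div}\big(\Theta_b\,j\,d^{-1}\nabla d\big)\ge\tfrac12\Theta_b\,j^2d^{-2}.$$
Multiplying this by $u^2$ and integrating yields a Hardy inequality. Together, these estimates show that
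$$\int\Theta_b\big(|\nabla_yu|^2+j^2d^{-2}u^2\big)\lesssim\int\Theta_b\big(|\nabla_y^\perp u|^2+d^2j^{-2}|\tilde\Delta_yu|^2\big).$$

Multiply by $\lambda_N(x)^{-2}$ and integrate in $x$. Do the same with $x$ and $y$ exchanged, and combine with (8). For large $\lambda_0$ the last term of (8) is absorbed, and we obtain
$$\int\Theta_b\Big(\frac{|h|^2}{d^2}+\frac{|\nabla u|^2}{\lambda^2}+\frac{j^2u^2}{\lambda^2d^2}\Big)\lesssim\int\Theta_b\Big(\frac{|\tilde\Box u|^2}{j}+\frac{r^2}{j^2}\big(|\tilde\Delta_xu|^2+|\tilde\Delta_yu|^2\big)\Big). \tag{9}$$

*Return to the Euclidean metric.* The volume density is comparable to $\lambda^{2n}$. The conformal transformation law and (1) give
$$\tilde\Delta_xu=(\lambda_N(x)\lambda_N(y))^{1-n/2}\,\lambda_N(x)^{-2}\big(\Delta_xw+O(\lambda^{2\eta})w\big),$$
and similarly in $y$. Also $\lambda_N(y)/\lambda_N(x)=1+O(\lambda^\eta r)$. So the right side of (9) is
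$$\lesssim\|j^{-1/2}\mathcal Lw\|_b^2+\|\lambda^{2\eta}w\|_b^2 .$$
The left side controls $\|\mu w\|_b^2$. It also controls $\|\lambda^{-\eta}r^{-1}\nabla_+w\|_b^2$, because
$$|\nabla_+w|\lesssim\lambda^{n-1}\big(|h|_{\tilde g}+\lambda^\eta r|\nabla u|_{\tilde g}\big)+\lambda^\eta|w|.$$
Finally $\mu\gtrsim\lambda^{4\eta}$ on $\mathcal R$, so the term $\|\lambda^{2\eta}w\|_b$ is absorbed. ∎

We will apply Proposition 6 to functions that do not vanish near the diagonal. They and their first two derivatives will be bounded by $M(r/2)$ times a power of $\mu$. For fixed $N$, we have $r/2\ge d^2$ when $d$ is small. So (7) allows us to insert and then remove a cutoff at the diagonal, and all the norms below are finite.

## 6. Absorbing the Hölder coefficients

Fix $b=1-2\varepsilon$, so that $a+b=n-\varepsilon$. Put
$$\mathcal N=\|\mu K\|_b,\qquad \mathcal B=\sup_{V_0}\lambda_N^{(n-\varepsilon)/2}.$$
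The letter $C'$ denotes constants that may depend on $\lambda_0$ but not on $N$.

**Proposition 7.** *If $\lambda_0$ is large enough, then $\mathcal N\le C'\mathcal B$ for all $N$.*

The proof has five steps.

### Step 1: reduction to an inner region

Fix an open set $V_2$ with $D_0\subset V_2\Subset V_0$. We first claim that
$$\|1_{\{x\notin V_2\}}\,\mu K\|_b\le C'\mathcal B. \tag{10}$$
Where $t(x)\ge2t_0$, we have $\lambda\le C'$, and (7) bounds the integral by $C'$. The remaining points $x$ lie in a compact subset of $V\setminus D$. There we use $\Theta_b\mu^2\lesssim(\lambda r)^{n-\varepsilon}r^{-2}$ and $|K|\lesssim r^{7/4-n}$. This proves (10).

Next put $\mathcal N_0=\|1_{\{x\in V_2,\ r<\ell\}}\,\mu K\|_0$. We claim that
$$\mathcal N\lesssim\mathcal N_0+C'\mathcal B. \tag{11}$$

Fix $x$. If $u(y)$ has compact support in $\mathbb R^n\setminus\{x\}$ and $\Delta u=\operatorname{div}A+f$, then
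$$\int r^{n-\varepsilon}\big(|\nabla u|^2+r^{-2}u^2\big)\,dy\lesssim\int r^{n-\varepsilon}\big(|A|^2+r^2f^2\big)\,dy .$$
To see this, regard $r^cu$, with $c=n-1-\varepsilon/2$, as a function on the cylinder with coordinate $\log r$. On spherical harmonics of degree $k$, the conjugated Laplacian has symbol
$$(i\xi-c-k)(i\xi-c+n-2+k).$$
Its modulus is $\gtrsim1+\xi^2+k^2$, so the operator is invertible from $H^1$ to $H^{-1}$.

By freezing the coefficient, the same estimate holds for $Q$ in a fixed small ball about $x$. Apply it to $K(x,\cdot)$, cut off at that fixed scale and at the scale $1/\lambda$. With Caccioppoli's inequality, this gives
$$\int_{4/\lambda<r<10\ell}r^{n-\varepsilon-2}K^2\,dy\lesssim\int_{1/\lambda<r<4/\lambda}r^{n-\varepsilon-2}K^2\,dy+1 .$$
Multiply by $\lambda^{n-\varepsilon}$, integrate over $V_2$, and use (10). This proves (11).

### Step 2: regularization at the scale $1/\mu$

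By (4) and (6), for $i=1,2$,
$$|\nabla^i\log\mu|\lesssim(j^\eta/r)^i\le\mu^i,\qquad |\nabla_+\log\mu|\lesssim(\lambda j)^\eta,\qquad |\nabla\log\Theta_b|\lesssim\mu. \tag{12}$$
Let $B_X\subset\mathbb R^{2n}$ be the ball about $X$ of radius $c/\mu(X)$, where $c$ is small and fixed. Each of $r,\lambda,j,\mu,\Theta_b$ is comparable to a constant on $2B_X$. Define
$$K^*(X)=\Big(\frac1{|2B_X|}\int_{2B_X}K^2\Big)^{1/2},\qquad Y(X)=\frac1{|B_X|}\int_{B_X}|\nabla_+K|+\mu^{1-\alpha}K^*(X).$$
By Fubini's theorem, these averages are bounded in all our weighted norms, at the cost of slightly enlarging the region of integration. We use them only where $r\le5\ell$ and $x$ lies in a fixed compact subset of $V_0$.

Write $\gamma_2(x)\gamma_1(y)=e^{2H}$.

**Lemma 8.** *There is a smooth function $w$ such that*
$$|w-e^HK|+\mu^{-1}|\nabla w-e^H\nabla K|+\mu^{-2}(|\Delta_xw|+|\Delta_yw|)\lesssim\mu^{-\alpha}K^*, \tag{13}$$
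$$|\nabla_+w|+\mu^{-1}|\nabla\nabla_+w|\lesssim Y, \tag{14}$$
*and*
$$\Box w=\nabla_+\cdot A+F,\qquad |A|\lesssim\mu^{1-\alpha}K^*,\qquad |F|\lesssim(\lambda j)^\eta\mu^{1-\alpha}Y. \tag{15}$$

*Proof.* First let $\kappa$ be a constant comparable to $\mu(X)$ and so large that $B(X,10/\kappa)\subset B_X$. With convolution in $\mathbb R^{2n}$, put
$$w_\kappa=m_\kappa*(e^HK),\qquad H^\sharp=m_\kappa*H,\qquad H^\flat=H-H^\sharp,\qquad u=e^{H^\sharp}K.$$
We have $|H^\flat|\lesssim\kappa^{-\alpha}$ and $|\nabla^iH^\sharp|\lesssim\kappa^{i-\alpha}$ for $i\ge1$.

By Schauder estimates, $K$ differs on $B_X$ from a harmonic function by $O(\kappa^{-\alpha}K^*)$, and the gradients differ by $O(\kappa^{1-\alpha}K^*)$. Convolution with $m_\kappa$ fixes harmonic functions. So the first two bounds in (13) hold near $X$ for both $w_\kappa$ and $u$. The identity
$$\nabla_+w_\kappa=m_\kappa*\nabla_+u+(\nabla_+m_\kappa)*(e^HK-u)$$
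gives (14) for $w_\kappa$ near $X$.

The equation $PK=0$ is equivalent to
$$(\nabla_x+\nabla_xH^\sharp)\cdot\big(e^{2H^\flat}(\nabla_xu-u\nabla_xH^\sharp)\big)=0 .$$
On expanding, the two terms $\nabla_xH^\sharp\cdot\nabla_xu$ cancel. We are left with
$$\Delta_xu=u\Delta_xH^\sharp-2\operatorname{div}_x(H^\flat\nabla_xu)+\operatorname{div}_xO(\kappa^{1-2\alpha}K^*)+O(\kappa^{2-2\alpha}K^*).$$
Also $e^HK=u+H^\flat u+O(\kappa^{-2\alpha}K^*)$. Convolve with $m_\kappa$, and replace $u$ by $w_\kappa$ in the terms linear in $H$. This gives
$$\Delta_xw_\kappa=m_\kappa*\Big[w_\kappa\Delta_xH^\sharp-2\operatorname{div}_x(H^\flat\nabla_xw_\kappa)+\Delta_x(H^\flat w_\kappa)\Big]+O(\kappa^{2-2\alpha}K^*). \tag{16}$$
In particular $|\Delta_xw_\kappa|\lesssim\kappa^{2-\alpha}K^*$.

We now use that $H$ is a function of $x$ plus a function of $y$. First,
$$\Delta_xH^\sharp=\nabla_+\cdot\nabla_xH^\sharp.$$
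Second, $H^\flat=\nabla_+\cdot B$ with $|B|\lesssim\kappa^{-1-\alpha}$. Indeed, let $f$ be either summand of $H$, and let $\bar m_\kappa$ be the marginal of $m_\kappa$ on $\mathbb R^n$. Then
$$f-\bar m_\kappa*f=\operatorname{div}\int_0^1\!\!\int\bar m_\kappa(k)\,k\,f(\cdot-sk)\,dk\,ds,$$
and the integral is $O(\kappa^{-1-\alpha})$ because $\bar m_\kappa$ is even.

Insert these two representations in (16), and move $\nabla_+$ outside by the product rule. In the remainder it falls on $w_\kappa$ or $\nabla_xw_\kappa$, where (14) applies. The same argument works in $y$. Hence
$$\Box w_\kappa=\nabla_+\cdot A_\kappa+F_\kappa,\qquad |A_\kappa|\lesssim\kappa^{1-\alpha}K^*,\qquad |F_\kappa|\lesssim\kappa^{1-\alpha}Y .$$

Finally take a smooth dyadic partition of unity $\psi_\kappa=\psi(\kappa/\mu)$, supported where $\kappa$ is as above. Put $w=\sum\psi_\kappa w_\kappa$. The derivatives of the $\psi_\kappa$ sum to zero. So in every term containing such a derivative we may subtract $e^HK$ from $w_\kappa$, or $e^H\nabla K$ from $\nabla w_\kappa$. With (12), this proves (13) and (14). It also proves (15), with
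$$A=\sum(\psi_\kappa A_\kappa+w_\kappa\nabla_-\psi_\kappa),\qquad F=\sum\big(\psi_\kappa F_\kappa+\nabla_+\psi_\kappa\cdot(\nabla_-w_\kappa-A_\kappa)\big).\qquad∎$$

### Step 3: a first use of the Carleman estimate

Choose $\chi\in C_c^\infty(V_0)$ equal to one near $\overline V_2$. Let $\zeta=\chi(x)\zeta_0(r/\ell)$, where $\zeta_0$ is smooth, equals one on $[0,1]$, and vanishes on $[2,\infty)$.

Fix an open set $V_3$ with $\operatorname{supp}\chi\subset V_3\Subset V_0$, and put $\mathcal R'=\{x\in V_3,\ 0<r<3\ell\}$. Let $\zeta_1$ be a similar cutoff, supported in $r\le5\ell$, and equal to one for $x$ near $\overline V_3$ and $r\le4\ell$.

Each derivative of a cutoff or of a power of $\lambda$ costs at most a constant times $\ell^{-1}=\lambda^{4\eta}\lesssim\mu$. By (6),
$$\lambda^{\alpha-1}j^{-1/2}\mu^{1-\alpha}\lesssim j^{-4\varepsilon}d^{\alpha-1}\lesssim1.$$
So (13) gives
$$j^{-1/2}\mathcal L(\lambda^{\alpha-1}\zeta_1w)\lesssim\mu K^*.$$
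Proposition 6 then yields
$$\|\lambda^{\alpha-1-\eta}r^{-1}\zeta_1\nabla_+w\|_b\lesssim\mathcal N .$$
By (13), $|\nabla_+K|\lesssim|\nabla_+w|+\mu^{1-\alpha}K^*$. It follows that
$$\mathcal K:=K^*+j^{-1}\lambda^{\alpha-1-\eta}\,Y\quad\text{satisfies}\quad\|1_{\mathcal R'}\,\mu\mathcal K\|_b\lesssim\mathcal N. \tag{17}$$

### Step 4: averaging over translations

Put
$$\nu=\lambda^{1/2-3\varepsilon}(j+\lambda^\varepsilon),\qquad \tau=\log\nu.$$
For $\phi\in C_c^\infty(B(0,1))$, define
$$S_\phi f(X)=\int f\big(X+\nu(X)^{-1}(k,k)\big)\phi(k)\,dk.$$
Also define
$$\mathcal Mf(X)=\int_{|k|<1}\big|f\big(X+\nu(X)^{-1}(k,k)\big)\big|\,|k|^{1-n}\,dk .$$
Constants may now depend on $\phi$.

We have $j/(j+\lambda^\varepsilon)\le j^{1/4}\lambda^{-25\eta}$. Together with (1), (4) and (6), this gives
$$|\nabla_+\tau|+r|\nabla\nabla_+\tau|+r|\nabla\tau|+r^2\big(|\nabla\tau|^2+|\nabla^2\tau|\big)\lesssim(\lambda j)^{2\eta}, \tag{18}$$
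$$|\nabla\tau|\lesssim\lambda^\eta+r^{-1}j^{1/2}\lambda^{-25\eta}\lesssim\mu. \tag{19}$$

For $|k|\le1$, the map $X\mapsto X+\nu^{-1}(k,k)$ preserves $x-y$. For fixed $x-y$ it is $C^1$-close to the identity, by (18). It changes all our weights by bounded factors, since their logarithmic $\nabla_+$-derivatives are $O(\lambda^\eta j)$, which is much smaller than $\nu$. So $\mathcal M$ is bounded in our weighted norms from $\mathcal R'$ to $\operatorname{supp}\zeta$. The fundamental theorem of calculus gives
$$\Big|S_\phi f-f\int\phi\Big|\lesssim\nu^{-1}\mathcal M(\nabla_+f). \tag{20}$$

Let $\phi'=\operatorname{div}(k\phi)$, which has integral zero. The chain rule reads
$$\nabla S_\phi f=S_\phi\nabla f+(\nabla\tau)S_{\phi'}f.$$
It implies
$$\mu|S_\phi w|+|\nabla S_\phi w|\lesssim\mu\,\mathcal MK^*,\qquad |\nabla_+S_\phi w|\lesssim\mathcal MY. \tag{21}$$
It also gives the identities
$$\Box S_\phi w=S_\phi\Box w+\nabla_-\tau\cdot\nabla_+(S_{\phi'}w)+\nabla_+\tau\cdot S_{\phi'}\nabla_-w+(\Box\tau)S_{\phi'}w,$$
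$$\Delta_xS_\phi w=S_\phi\Delta_xw+2\nabla_x\tau\cdot S_{\phi'}\nabla_xw+(\Delta_x\tau)S_{\phi'}w+|\nabla_x\tau|^2S_{\phi''}w,$$
and the analogue of the second in $y$.

Integration by parts in $k$ shows that $|S_\phi(\nabla_+\cdot A)|\lesssim\nu\mathcal MA$. By (14) and (20),
$$|S_{\phi'}\nabla w|+\mu|S_{\phi'}w|+\mu|S_{\phi''}w|\lesssim(\mu/\nu)\,\mathcal MY.$$
Combining these bounds with (13), (15), (18), (19) and $r\mu=j\le\nu$, we obtain
$$\mathcal L(S_\phi w)\lesssim(\lambda j)^{3\eta}\,\mathcal M\Big[\nu\mu^{1-\alpha}K^*+\Big(\mu^{1-\alpha}+\frac\mu\nu\Big)Y\Big]+\frac{j^{1/2}}{\lambda^{25\eta}\,r}\,|\nabla_+S_{\phi'}w| .$$

Substitute $K^*\le\mathcal K$ and $Y\le j\lambda^{1-\alpha+\eta}\mathcal K$, and divide by $j^{1/2}\mu$. Apart from a factor $\lambda^\eta$, the three coefficients in the bracket become
$$j^{-1/2}\nu\mu^{-\alpha}\lesssim j^{-4\varepsilon}\lambda^{1/2-2\varepsilon}r^\alpha,$$
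$$j^{1/2}\lambda^{1-\alpha}\mu^{-\alpha}=j^{-4\varepsilon}\lambda^{1/2-4\varepsilon}r^\alpha,$$
$$j^{1/2}\lambda^{1-\alpha}\nu^{-1}\le j^{-1/2}\lambda^{-\varepsilon}.$$
Since $r^\alpha\le r^{1/2-\varepsilon}\lesssim(d/\lambda)^{b/2}$, each of them is $\lesssim(\lambda j)^{-\varepsilon}(1+d)^{b/2}$. This is where $\alpha>1/2$ is decisive. We conclude that
$$j^{-1/2}\mathcal L(S_\phi w)\lesssim\lambda^{-\eta}(1+d)^{b/2}\mu\,\mathcal M\mathcal K+\lambda^{-25\eta}r^{-1}|\nabla_+S_{\phi'}w|. \tag{22}$$
By (17), the first term on the right has $\|\cdot\|_0$-norm $\lesssim\lambda_0^{-\eta}\mathcal N$ on $\operatorname{supp}\zeta$.

### Step 5: absorption

To control the last term of (22), put
$$E(\phi,\theta)=\|\lambda^{-\theta}r^{-1}\zeta\,\nabla_+S_\phi w\|_0 .$$
By (21) and (17), $E(\phi,\theta)\lesssim\mathcal N$ for every $\phi$ when $\theta\ge1$.

For $\theta\ge4\eta$, apply Proposition 6 in the norm $\|\cdot\|_0$ to $\lambda^{-\theta}\zeta S_\phi w$. By (21), every term in which a derivative falls on $\lambda^{-\theta}\zeta$ is $O(\mu\mathcal MK^*)$. So (22) gives
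$$E(\phi,\theta+\eta)\lesssim\mathcal N+E(\phi',\theta+25\eta).$$
After finitely many iterations, we get
$$E(\phi,\theta)\lesssim\mathcal N\qquad\text{for every }\phi\text{ and every }\theta\ge5\eta. \tag{23}$$

Now fix $\phi$ with $\int\phi=1$, and apply Proposition 6 to $\zeta S_\phi w$, again in the norm $\|\cdot\|_0$. There are three kinds of terms on the right.

* The terms from (22) contribute $\lesssim\lambda_0^{-\eta}\mathcal N$, by (17) and (23).
* Terms with a derivative on $\zeta_0(r/\ell)$ are $O(\ell^{-1}\mu\mathcal MK^*)$. They are supported where $d$ is comparable to $\lambda^{1-4\eta}$. There $\ell^{-1}\lesssim\lambda^{-\eta}(1+d)^{b/2}$, so they also contribute $\lesssim\lambda_0^{-\eta}\mathcal N$.
* The remaining terms have a derivative on $\chi$. They are $O(\mu\mathcal MK^*)$ and involve $K$ only at points with $x\notin V_2$. By (10) they contribute at most $C'\mathcal B$.

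Hence
$$\|\mu\zeta S_\phi w\|_0\lesssim\lambda_0^{-\eta}\mathcal N+C'\mathcal B.$$
By (13), (14) and (20),
$$|S_\phi w-e^HK|\lesssim\nu^{-1}\mathcal MY+\mu^{-\alpha}K^*\lesssim\lambda^{-\eta}(\mathcal M\mathcal K+\mathcal K).$$
Therefore $\mathcal N_0\lesssim\lambda_0^{-\eta}\mathcal N+C'\mathcal B$. Insert this in (11). Since $\mathcal N$ is finite, the first term is absorbed when $\lambda_0$ is large. This proves Proposition 7. ∎

## 7. Proof of Proposition 4

Fix $\lambda_0$ as in Proposition 7. Let $B\subset V_2$ be a ball about $p$ on which $t<\sigma$. For a $\gamma_1$-solution $u$ on an open subset of $B$, define
$$Tu(x)=\int\gamma_1(y)\big(u(y)\nabla_yK(x,y)-K(x,y)\nabla u(y)\big)\cdot\nabla\psi(y)\,dy .$$
Here $\psi$ is any cutoff supported in the domain of $u$ and equal to one near $x$.

The vector field in the integrand is divergence free for $y\neq x$, so the value does not depend on $\psi$. Keeping $\psi$ fixed as $x$ varies shows that $Tu$ is a $\gamma_2$-solution. By hypothesis, $T1=1$ on $B\setminus D$. Unique continuation gives $T1=1$ on $B$.

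Apply $T$ to $u-u(x)$, with a cutoff at the scale $1/\lambda_N(x)$. Since $u$ is locally Lipschitz, Cauchy–Schwarz and Caccioppoli's inequality give
$$|Tu(x)-u(x)|^2\le C\lambda^{2-n}\int_{1/\lambda<r<4/\lambda}K^2\,dy$$
for large $N$, uniformly for $x$ in a compact subset $L$ of the domain of $u$. On this annulus, $\Theta_b\mu^2$ is comparable to $\lambda^2$. Proposition 7 therefore gives
$$\int_L|Tu-u|^2\,dx\le C\,\frac{\sup_{V_0}\lambda_N^{\,n-\varepsilon}}{\inf_B\lambda_N^{\,n}}\le C\exp\Big(\frac N\eta\big[(n-\varepsilon)(t_0+\sigma)-n(t_0-\sigma)+o(1)\big]\Big).$$
By (3), the right side tends to zero as $N\to\infty$. So $Tu=u$. In particular, every local $\gamma_1$-solution in $B$ is also a $\gamma_2$-solution.

Solve the $\gamma_1$-equation on a small ball about $p$ with boundary values $x_1,\dots,x_n$. By rescaling and Schauder estimates, the solutions $u_i$ have linearly independent gradients near $p$. Put
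$$E_i=\gamma_1\nabla u_i,\qquad q=\gamma_2/\gamma_1.$$
These are locally of class $C^{0,\alpha}$, and $\operatorname{div}E_i=\operatorname{div}(qE_i)=0$. Consequently, near $p$,
$$E_i(x)\cdot\nabla(m_\kappa*q)(x)=\int\nabla m_\kappa(x-y)\cdot\big(E_i(x)-E_i(y)\big)\big(q(y)-q(x)\big)\,dy=O(\kappa^{1-2\alpha}).$$
Since the $E_i$ form a frame and $\alpha>1/2$, letting $\kappa\to\infty$ shows that $q$ is constant near $p$. As $q=1$ outside $D$, we have $\gamma_1=\gamma_2$ near $p$.

This proves Proposition 4, and with it Theorem 1. ∎

## References

1. K. Astala and L. Päivärinta, *Calderón's inverse conductivity problem in the plane*, Ann. of Math. 163 (2006).
2. P. Caro and K. M. Rogers, *Global uniqueness for the Calderón problem with Lipschitz conductivities*, Forum Math. Pi 4 (2016).
3. L. Chen, Y. Jiang, H. Liu and L. Tao, *Determining $W^{1,n}$ conductivities for Calderón's problem in $\mathbb R^n$*, arXiv:2610.01529.
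4. L. Chen, Y. Jiang, H. Liu and L. Tao, *Determining Schrödinger potentials on Riemannian manifolds*, arXiv:2609.18711.
5. B. Haberman, *Uniqueness in Calderón's problem for conductivities with unbounded gradient*, Comm. Math. Phys. 340 (2015).
6. B. Haberman and D. Tataru, *Uniqueness in Calderón's problem with Lipschitz conductivities*, Duke Math. J. 162 (2013).
7. L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.
8. O. Imanuvilov, G. Uhlmann and M. Yamamoto, *The Calderón problem with partial data in two dimensions*, J. Amer. Math. Soc. 23 (2010).
9. V. Isakov, *On uniqueness in the inverse conductivity problem with local data*, Inverse Probl. Imaging 1 (2007).
10. C. Kenig, J. Sjöstrand and G. Uhlmann, *The Calderón problem with partial data*, Ann. of Math. 165 (2007).
11. K. Krupchyk and G. Uhlmann, *The Calderón problem with partial data for conductivities with 3/2 derivatives*, Comm. Math. Phys. 348 (2016).
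12. W. Littman, G. Stampacchia and H. Weinberger, *Regular points for elliptic equations with discontinuous coefficients*, Ann. Scuola Norm. Sup. Pisa 17 (1963).
13. M. Liu, *Boundary measurements and unique continuation for scalar Hölder conductivities*, arXiv:2612.10207.
14. OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, 24 September 2026, github.com/openai/math.
15. OpenAI, *Nonuniqueness for bounded measurable scalar conductivities in three dimensions*, preprint, 23 September 2026, github.com/openai/math.
16. J. Sylvester and G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987).
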